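\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\RR}{\mathcal R}
\newcommand{\bN}{\mathbf N}
\newcommand{\bL}{\mathbf L}
\newcommand{\dx}{\partial_x}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\ft}{\widehat}

\begin{document}

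\title[Fractional KdV with white noise dispersion]
{Fractional KdV equations with white noise dispersion:\\
global regularity beyond the mass-critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fractional Korteweg-de Vries equation on the line and on the circle, with the dispersion $|D|^\alpha\dx$ multiplied by a white noise in time. We prove that, for $\alpha>\frac13$, smooth solutions of any size are almost surely global, however weak the noise. This range contains the mass-critical and mass-supercritical exponents $\frac13<\alpha\le\frac12$, for which the deterministic equation is expected to blow up. For every $\alpha>0$, we show that shocks do not form: a solution can break down only by leaving a Besov space of negative regularity. We also prove that the periodic Benjamin-Ono and intermediate long wave equations with white noise dispersion are unconditionally globally well-posed in $L^2$. The proofs rest on normal form reductions carried out with It\^o's formula.
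\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Fractional KdV with white noise dispersion}

Let $W$ be a standard real Brownian motion, and let $\M=\R$ or $\T=\R/(2\pi\Z)$. We consider real-valued solutions of the fractional Korteweg-de Vries equation (KdV) with white noise dispersion:
\begin{equation}\label{fkdv}
du+|D|^\alpha\dx u\circ dW+\dx(u^2)\,dt=0,\qquad (t,x)\in\R_+\times\M .
\end{equation}
Our aim is to determine how much random dispersion is enough to prevent the singularities of the Burgers equation.

If $W_t$ is replaced by $t$, then \eqref{fkdv} is KdV for $\alpha=2$ and the Benjamin-Ono equation (BO) for $\alpha=1$. This deterministic family conserves the mass $\|u\|_{L^2}^2$ and an energy. It is mass-critical at $\alpha=\frac12$ and energy-critical at $\alpha=\frac13$; see \cite{LPS}. On the basis of numerical simulations, Klein and Saut \cite{KS} conjectured that solutions are global for $\alpha>\frac12$, and that large solutions can blow up for $0<\alpha\le\frac12$. For global results in part of the range $\alpha>\frac12$, see \cite{MPV1,MPV2}.

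White noise dispersion was studied for the nonlinear Schr\"odinger equation by de Bouard and Debussche \cite{dBD}. Debussche and Tsutsumi \cite{DT} showed that it prevents blowup for the mass-critical equation on the line. The simulations in \cite{BdBD} suggest that this remains true for some mass-supercritical powers.

For equations of KdV type, the existing theory is pathwise. Following \cite{CG}, a path $w$ is called $(\rho,\gamma)$-irregular if
\begin{equation}\label{Phi}
\Phi_{t,r}(a)=\int_r^te^{iaw_{t'}}\,dt'
\qquad\text{satisfies}\qquad
|\Phi_{t,r}(a)|\les\jb a^{-\rho}|t-r|^\gamma ,
\end{equation}
and the theory uses $\gamma>\frac12$. Chouk, Gubinelli, Li, Li, and Oh \cite{CGLLO} treated KdV with dispersion modulated by such a path. They also treated BO and the intermediate long wave equation (ILW) when $\rho\ge1$. Gubinelli, Li, Li, and Oh \cite{GLLO} proved unconditional uniqueness in $L^2(\T)$ for the modulated BO when $\rho>\frac52$. Robert \cite{Rob} handled general dispersive perturbations of the Burgers equation with sufficiently irregular modulations.

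To recover the derivative in the nonlinearity from \eqref{Phi}, one needs $\alpha\rho\ge1$. Brownian paths satisfy \eqref{Phi} with $\gamma>\frac12$ only for $\rho<1$. Hence these methods do not reach \eqref{fkdv} when $\alpha\le1$. The deterministic arguments do not apply either, because the noise destroys the conservation of energy. To our knowledge, global existence of smooth solutions to \eqref{fkdv} was open for every $0<\alpha\le1$, including the case of BO.

\subsection{Main results}

We work with the more general equation
\begin{equation}\label{eq}
du+i\omega(D)u\circ dW+\dx(u^2)\,dt=0,\qquad u|_{t=0}=u_0 .
\end{equation}

\begin{definition}\label{DEF:om}
Let $\alpha>0$. We say that $\omega:\R\to\R$ is a \emph{dispersion of exponent $\alpha$} if it is odd, continuous, smooth away from $0$, and
\[
|\omega^{(j)}(\xi)|\les_j\xi^{1+\alpha-j}\quad(\xi\ge1,\ j\ge0),
\qquad
\omega''(\xi)\ges\xi^{\alpha-1}\quad(\xi\text{ large}).
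\]
\end{definition}

Equation \eqref{fkdv} corresponds to $\omega=|\xi|^\alpha\xi$. Other examples are ILW, with $\omega=\xi^2\coth(h\xi)-\xi/h$ and $\alpha=1$, and the Whitham equation with surface tension, for which $\alpha=\frac12$. The class is stable under multiplication by positive constants, so the intensity of the noise is arbitrary.

Set $S(w)=e^{-iw\omega(D)}$. By a solution of \eqref{eq} we mean a solution of
\begin{equation}\label{mild}
u(t)=S(W_t)u_0-\int_0^tS(W_t-W_r)\,\dx(u^2)(r)\,dr .
\end{equation}
For $u_0\in H^s(\M)$ with $s>\frac32$, there is a unique maximal solution $u\in C([0,T^*);H^s(\M))$; see Section \ref{SEC:2}. Our first result states that it is global.

\begin{theorem}[global regularity]\label{THM:1}
Let $\omega$ be a dispersion of exponent $\alpha>\frac13$. Let $\M=\R$ or $\T$, $s>\frac32$, and $u_0\in H^s(\M)$. Then, almost surely, $T^*=\infty$ and
\[
\limsup_{t\to\infty}\frac1t\log\|u(t)\|_{H^s}\le C,
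\]
where $C$ depends only on $\omega$, $s$, and $\|u_0\|_{L^2}$.
\end{theorem}

The next result holds for all positive $\alpha$. We write $\|u\|_{\CC^{-\beta}}=\sup_NN^{-\beta}\|P_Nu\|_{L^\infty}$, where $P_N$ are the Littlewood-Paley projectors.

\begin{theorem}[absence of shocks]\label{THM:2}
Let $\omega$ be a dispersion of exponent $\alpha>0$. Let $\M=\R$ or $\T$, $s>\frac32$, and $u_0\in H^s(\M)$. Then, almost surely on the event $\{T^*<\infty\}$,
\[
\int_0^{T^*}\|u(t)\|_{\CC^{-\beta}}^2\,dt=\infty\qquad\text{for every }0<\beta<\alpha .
\]
In particular, a solution that stays bounded cannot lose regularity.
\end{theorem}

\begin{remark}
(i) The condition $\alpha>0$ in Theorem \ref{THM:2} cannot be dropped. For $\alpha=0$, the solutions of \eqref{fkdv} are $U(t,x-W_t)$, where $U$ solves the Burgers equation, and they form shocks while staying bounded.

(ii) We do not know whether Theorem \ref{THM:1} holds for $0<\alpha\le\frac13$. The restriction comes only from Lemma \ref{LEM:Str}.

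(iii) In both theorems, the exceptional null set may depend on $u_0$.
\end{remark}

For BO and ILW on the circle, we can go down to the regularity of the mass. By an \emph{$L^2$-solution} we mean an adapted process with weakly continuous paths in $L^2(\T)$ that satisfies \eqref{mild} in $H^{-2}(\T)$. The mean $\bar u$ is conserved, and it is removed by the transformation $u\mapsto u(t,x+2\bar ut)-\bar u$. We therefore assume that it vanishes.

\begin{theorem}[unconditional well-posedness]\label{THM:3}
Let $\omega$ be a dispersion of exponent $\alpha\ge1$. For every $u_0\in L^2(\T)$ with mean zero, \eqref{eq} has a global $L^2$-solution, which is unique up to indistinguishability. It belongs to $C(\R_+;L^2(\T))$ and conserves the mass almost surely. If $u$ and $\wt u$ are two such solutions with $\|u_0\|_{L^2},\|\wt u_0\|_{L^2}\le R$, then
\begin{equation}\label{Lip}
\EE\sup_{0\le t\le T}\|u(t)-\wt u(t)\|_{L^2}^4\le C(R,T)\,\|u_0-\wt u_0\|_{L^2}^4 .
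\end{equation}
\end{theorem}

For comparison, Mo\c{s}incat and Pilod \cite{MP} proved unconditional uniqueness for the deterministic BO in $H^s$ for $s>3-\sqrt{33/4}$.

\subsection{Normal form reductions by It\^o's formula}

In terms of the profile $v=S(-W_t)u$, each multilinear interaction carries a factor $e^{-i\Omega W_t}$, where $\Omega$ is its resonance function. A normal form reduction integrates this factor by parts in time and then substitutes the equation; see \cite{BIT}. For modulated equations, this was done in \cite{GLLO} with the primitive $\Phi$ in \eqref{Phi}. For a Brownian path, that primitive has size about $|\Omega|^{-1}$. We use a conditional expectation of the primitive:
\[
\int_t^\infty\EE\big[e^{-i\Omega W_r}\,\big|\,\mathcal F_t\big]\,dr=\frac{2}{\Omega^2}\,e^{-i\Omega W_t}.
\]
This gains two powers of $\Omega$ at the cost of a martingale. It is an instance of the perturbed test function method \cite{PSV}, or of the It\^o-Tanaka trick \cite{FGP}. Since the problem is quasilinear for $\alpha<1$, we correct the energy instead of the unknown, as in \cite{CKSTT,HITW}.

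When a frequency $\mu$ interacts with two frequencies of size $N\ge\mu$, we have $|\Omega|\sim\mu N^\alpha$. One reduction then leaves a quartic term of the schematic form
\[
N^{-2\alpha}\int(\dx^{-1}P_\mu u)\,(\dx P_\lambda u)\,\big||D|^sP_Nu\big|^2\,dx .
\]
For $\lambda\les\mu$, this term is controlled by the $\CC^{-\beta}$-norm with $\beta<\alpha$. For $\lambda\gg\mu$, it is again non-resonant. We iterate along such increasing chains of low frequencies. Each step gains $N^{-2\alpha}$, so finitely many steps absorb the loss of a derivative. This proves Theorem \ref{THM:2} in Section \ref{SEC:3}.

In Section \ref{SEC:4}, we show that the mass alone controls the $L^2_t\CC^{-\beta}_x$-norm for some $\beta<\alpha$, provided that $\alpha>\frac13$. The argument combines the random dispersive estimate of \cite{dBD} with the frequency-dependent time intervals of \cite{BGT,KT}. Theorem \ref{THM:3} is proved in Section \ref{SEC:5}.

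\section{Notations and preliminary tools}\label{SEC:2}

We write $f(x)=\int\ft f(\xi)e^{ix\xi}d\xi$, where $d\xi$ is the counting measure on $\Z$ if $\M=\T$. We endow $\M$ with the measure $dx/(2\pi)$, and set $\|f\|_{H^s}^2=\int\jb\xi^{2s}|\ft f|^2d\xi$. The filtration $(\mathcal F_t)$ satisfies the usual conditions, and $W$ is an $(\mathcal F_t)$-Brownian motion.

Let $\varphi$ be an even smooth function with $0\le\varphi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set $\chi_1=\varphi$ and $\chi_N(\xi)=\varphi(\xi/N)-\varphi(2\xi/N)$ for $N=2,4,\dots$. Let $P_N=\chi_N(D)$ and $\wt P_N=P_{N/2}+P_N+P_{2N}$, with $P_{1/2}=0$.

The group $S(w)$ is unitary and strongly continuous on each $H^s$, and it commutes with $\dx$. Hence the classical energy method \cite{BS,Kato} applies to the equation for $v=S(-W_t)u$, for every continuous path $W$. For $s>\frac32$, it yields a unique maximal solution $u\in C([0,T^*);H^s)$. This solution conserves the mass, and $\|u(t)\|_{H^s}\to\infty$ as $t\to T^*$ if $T^*<\infty$. Up to time $t$, it depends only on $W|_{[0,t]}$. Thus $u$ is adapted and $T^*$ is a stopping time.

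On the hyperplane $\Gamma_k=\{\xi_1+\dots+\xi_k=0\}$, define the resonance function
\[
\Omega=\omega(\xi_1)+\dots+\omega(\xi_k).
\]

\begin{lemma}\label{LEM:res}
There exist $\varepsilon_0,N_*>0$ with the following property. Let $k\ge3$, and let $(\xi_1,\dots,\xi_k)\in\Gamma_k$ satisfy $|\xi_1|\ge\dots\ge|\xi_k|\ge1$ and $|\xi_1|\ge N_*$. If $\sum_{j\ge4}|\xi_j|\le\varepsilon_0|\xi_3|$, then
\[
|\Omega|\sim|\xi_3|\,|\xi_1|^\alpha .
\]
\end{lemma}

\begin{proof}
For $y$ large and $1\le x\le y$, set $F(x)=\omega(x+y)-\omega(x)-\omega(y)$. The mean value theorem gives $|F(x)|\les xy^\alpha$. Choose $\xi_0\ge1$ such that $\omega''(\xi)\ges\xi^{\alpha-1}$ for $\xi\ge\xi_0$. Then $\omega'(\xi)\ges\xi^\alpha$ for large $\xi$, so $F(x)\ges y^\alpha$ for $x\le\xi_0$. For $\xi_0\le x\le y$, we have $F'(x)=\int_x^{x+y}\omega''\ges y^\alpha$. Therefore $F(x)\sim xy^\alpha$. Since $\omega$ is odd, this proves the case $k=3$.

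For $k\ge4$, let $\zeta=\sum_{j\ge4}\xi_j$. The resonance function of $(\xi_1+\zeta,\xi_2,\xi_3)$ has size $|\xi_3||\xi_1|^\alpha$. It differs from $\Omega$ by at most
\[
|\omega(\xi_1)-\omega(\xi_1+\zeta)|+\sum_{j\ge4}|\omega(\xi_j)|\les\varepsilon_0|\xi_3||\xi_1|^\alpha .
\]
The claim follows for small $\varepsilon_0$.
\end{proof}

Given a symbol $m$ on $\Gamma_k$, set
\[
\Lambda(m;f_1,\dots,f_k)=\int_{\Gamma_k}m\prod_{j=1}^k\ft f_j(\xi_j),
\qquad
\Lambda(m)=\Lambda(m;u,\dots,u).
\]
Let $\B\Lambda(m)$ be the sum of the $k$ terms obtained from $\Lambda(m)$ by replacing one copy of $u$ with $-\dx(u^2)$.

Suppose that $m$ is bounded and compactly supported. We have $\Lambda(m)=\Lambda(e^{-i\Omega W_t}m;v,\dots,v)$, and $v$ is adapted and locally Lipschitz in time with values in $H^{-2}$. It\^o's formula therefore gives
\[
d\Lambda(m)=\big[-\tfrac12\Lambda(\Omega^2m)+\B\Lambda(m)\big]\,dt-i\Lambda(\Omega m)\,dW .
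\]
In particular, if $|\Omega|$ is bounded below on the support of $q$, then
\begin{equation}\label{NF}
d\Lambda(\sigma)=\big[-\Lambda(q)+\B\Lambda(\sigma)\big]\,dt-i\Lambda(\Omega\sigma)\,dW,
\qquad \sigma=\frac{2q}{\Omega^2}.
\end{equation}
The same formula holds when the arguments are linear combinations of different solutions. In that case, $\B$ replaces each argument with the corresponding combination of nonlinearities.

\section{The modified energy and absence of shocks}\label{SEC:3}

In this section, we fix $s>\frac32$ and $0<\beta<\alpha$ with $\beta\le\frac12$. For the maximal $H^s$-solution, we set
\[
R=\|u_0\|_{L^2},\qquad E(t)=\|u(t)\|_{H^s}^2,\qquad Y(t)=\|u(t)\|_{\CC^{-\beta}} .
\]
Implicit constants may depend on $\omega$, $s$, $\beta$, and $R$. They do not depend on the large parameter $N_0$ introduced below.

\begin{proposition}\label{PROP:E}
There are adapted real processes $\wt E$, $\RR$, and $M$ on $[0,T^*)$ such that
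\[
\tfrac12E\le\wt E\le\tfrac32E,\qquad d\wt E=\RR\,dt+M\,dW,
\]
with $|\RR|\le C(1+Y^2)E$ and $|M|\le CE^{3/2}$. The constant $C$ depends only on $\omega$, $s$, $\beta$, and $R$.
\end{proposition}

\subsection{Multilinear estimates}

A \emph{configuration} is a tuple $\bN=(N,N';\mu_1,\dots,\mu_k)$ of dyadic numbers with
\[
N\ge N'\ge\max(N/8,\mu_1,\dots,\mu_k).
\]
We denote the corresponding frequencies by $(\xi,\xi',\zeta)$, with $\zeta=(\zeta_1,\dots,\zeta_k)$, and we set $\bar\zeta=\zeta_1+\dots+\zeta_k$. We call the first two arguments of a form \emph{high} and the others \emph{low}.

We write $m\in A\,\cS(\bN)$ if $m$ is a smooth function on the real hyperplane $\xi+\xi'+\bar\zeta=0$ with the following two properties. It is supported in the support of $\chi_N(\xi)\chi_{N'}(\xi')\prod_j\chi_{\mu_j}(\zeta_j)$. In the coordinates $(\xi',\zeta)$, it satisfies
\begin{equation}\label{symb}
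|\partial_{\xi'}^{\ell}\partial_{\zeta_1}^{\ell_1}\cdots\partial_{\zeta_k}^{\ell_k}m|
\les_{\ell,\ell_1,\dots,\ell_k} A\,N^{-\ell}\mu_1^{-\ell_1}\cdots\mu_k^{-\ell_k},
\end{equation}
uniformly in $\bN$. Finally, we set $U_j=\|\wt P_{\mu_j}u\|_{L^\infty}$. By Bernstein's inequality and the conservation of mass,
\begin{equation}\label{U}
U_j\les\min(\mu_j^{1/2},\mu_j^\beta Y),
\qquad
\sum_\mu\mu\|\wt P_\mu u\|_{L^\infty}\les E^{1/2}.
\end{equation}

\begin{lemma}\label{LEM:mult}
Let $m\in\cS(\bN)$. Then
\begin{equation}\label{m1}
|\Lambda(m)|\les\|\wt P_Nu\|_{L^2}\|\wt P_{N'}u\|_{L^2}\prod_iU_i\les N^{-2s}E\prod_iU_i .
\end{equation}
Suppose also that $N$ is large. The term of $\B\Lambda(m)$ coming from the $j$th low argument is bounded by
\begin{equation}\label{m2}
C\mu_j\,(N^\beta Y)^2\,N^{-2s}E\prod_{i\ne j}U_i ,
\end{equation}
and the terms coming from the high arguments are bounded by
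\begin{equation}\label{m3}
CN\,(N^\beta Y)\,N^{-2s}E\prod_iU_i .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{symb}, $m$ is the Fourier transform in $(\xi',\zeta)$ of a kernel with bounded $L^1$-norm. Hence $\Lambda(m;\cdot)$ is an average of integrals of products of translates of its arguments. It therefore satisfies H\"older's inequality, and each argument may be replaced by its projection under the relevant $\wt P$. This gives \eqref{m1}.

Let $u_{\rm lo}=\sum_{L\le64N}P_Lu$, so that $\|u_{\rm lo}\|_{L^\infty}\les N^\beta Y$. At frequencies of size at most $4N$, we have $u^2=u_{\rm lo}^2+h$, where $h$ is a sum of products $P_Lu\,P_{L'}u$ with $L\sim L'\ges N$. In particular,
\[
\|h\|_{L^1}\les N^{-2s}E .
\]
The derivative in $\dx(u^2)$ contributes the factor $\mu_j$ or $N$.

For the contribution of $h$, we put $h$ in $L^1$ and all the other arguments in $L^\infty$. For the contribution of $u_{\rm lo}^2$ to a low argument, we put $u_{\rm lo}^2$ in $L^\infty$ and the high arguments in $L^2$. For its contribution to a high argument, one of the two factors has frequency $\ges N$. Thus $\|\wt P_N(u_{\rm lo}^2)\|_{L^2}\les N^\beta Y\,N^{-s}E^{1/2}$, and likewise for $N'$. We then put the other high argument in $L^2$. This proves \eqref{m2} and \eqref{m3}.
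\end{proof}

\subsection{Iterated normal form reductions}

Fix a dyadic number $K\ge\max(2^8,8/\varepsilon_0)$. Let $n$ be the smallest integer with
\begin{equation}\label{n}
2n\alpha>1+\beta .
\end{equation}
Then $k\alpha\le\frac12(1+\beta)<s$ for all $k<n$. Let $N_0\ge32^nN_*$ be large.

\begin{definition}\label{DEF:gen}
A configuration $\bN=(N,N';\mu_1,\dots,\mu_k)$ is a \emph{$k$-chain} if
\[
\mu_1\ge2,\qquad\mu_{j+1}\ge K\mu_j\quad(1\le j<k),\qquad N\ge32^{1-k}N_0 .
\]
For a $k$-chain, we set
\[
c_\bN=\frac{N^{2s-2k\alpha}}{\mu_1\cdots\mu_k}.
\]
A \emph{form of generation $k$} is a sum $F_k=\sum_\bN\Lambda(q_\bN)$ over $k$-chains, with deterministic symbols $q_\bN\in\mu_k^2N^{2\alpha}c_\bN\,\cS(\bN)$.
\end{definition}

By \eqref{U} and the first inequality in \eqref{m1}, such a sum converges absolutely and is $O(E^{3/2})$.

Let $k\le n$. On the support of $q_\bN$, Lemma \ref{LEM:res} gives $|\Omega|\sim\mu_kN^\alpha$. Moreover, $\Omega$ satisfies \eqref{symb} there with $A=\mu_kN^\alpha$. This holds term by term if $\mu_k\sim N$. If $\mu_k\ll N$, it follows from
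\[
\Omega=-\bar\zeta\int_0^1\omega'(\xi'+\theta\bar\zeta)\,d\theta+\sum_j\omega(\zeta_j).
\]
Consequently,
\begin{equation}\label{sigma}
\sigma_\bN:=\frac{2q_\bN}{\Omega^2}\in c_\bN\,\cS(\bN),
\qquad
\Omega\sigma_\bN\in\mu_kN^\alpha c_\bN\,\cS(\bN).
\end{equation}

\begin{lemma}\label{LEM:step}
Let $1\le k\le n$, let $F_k$ be a form of generation $k$, and set $G_k=\sum_\bN\Lambda(\sigma_\bN)$. Then $|G_k|\les N_0^{-2\alpha}E$ and
\[
dG_k=(-F_k+F_{k+1}+\RR_k)\,dt+M_k\,dW,
\]
where $|\RR_k|\les(1+Y^2)E$ and $|M_k|\les E^{3/2}$. Here $F_{k+1}$ is a form of generation $k+1$ if $k<n$, and $F_{n+1}=0$.
\end{lemma}

\begin{proof}
We apply \eqref{NF} to each $q_\bN$ and sum over $\bN$. The estimates below show that all the series converge absolutely, with summable majorants as long as $E$ is bounded. This justifies the summation.

\medskip\noindent
$\bullet$ \textbf{Step 1: the correction and the martingale.}
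By \eqref{U}, \eqref{m1}, and \eqref{sigma},
\[
|\Lambda(\sigma_\bN)|\les N^{-2k\alpha}E\prod_j\mu_j^{-1/2},
\qquad
|\Lambda(\Omega\sigma_\bN)|\les N^{-\alpha}E\,U_k\prod_{j<k}\mu_j^{-1/2}.
\]
Summing over $\bN$, we obtain the bounds on $G_k$ and $M_k$. It remains to analyze $\B\Lambda(\sigma_\bN)$.

\medskip\noindent
$\bullet$ \textbf{Step 2: terms that need no cancellation.}
By \eqref{m2}, the term coming from the $j$th low argument is
\[
O\Big(N^{2\beta-2k\alpha}\,Y^2E\prod_{i\ne j}\mu_i^{-1/2}\Big).
\]
The sum over $\mu_j$ costs a factor $\log N$, and the remaining sums converge since $\beta<\alpha$.

By \eqref{m3}, the terms coming from the high arguments are
\[
O\Big(N^{1+\beta-2k\alpha}\,YE\prod_i\mu_i^{-1}U_i\Big).
\]
If $k=n$, then \eqref{U} and \eqref{n} show that their sum is $O(YE)$. If $\mu_k\ge N/K^2$, then $\mu_k^{-1}U_k\les N^{\beta-1}Y$, and their sum is $O(Y^2E)$. We put all these terms into $\RR_k$.

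\medskip\noindent
$\bullet$ \textbf{Step 3: the high arguments when $k<n$ and $\mu_k<N/K^2$.}
Write $\sigma=\sigma_\bN$ and $c=c_\bN$, and define
\[
p(\eta,\zeta)=\sigma(-\eta-\bar\zeta,\eta,\zeta)+\sigma(\eta,-\eta-\bar\zeta,\zeta),
\qquad
g(\eta,\zeta)=(\eta+\bar\zeta)\,p(\eta,\zeta).
\]
These functions are supported in $N/16\le|\eta|\le2N$. They satisfy \eqref{symb} in the variables $(\eta,\zeta)$, with $A=c$ and $A=cN$, respectively. Since $p(-\eta-\bar\zeta,\zeta)=p(\eta,\zeta)$, we have the cancellation
\begin{equation}\label{cancel}
g(\eta,\zeta)+g(-\eta-\bar\zeta,\zeta)=\bar\zeta\,p(\eta,\zeta).
\end{equation}

The two terms of $\B\Lambda(\sigma)$ under consideration add up to a form in the frequencies $(\eta_1,\eta_2,\eta_3,\zeta)$, with symbol $ig(\eta_3,\zeta)$. After symmetrization in $\eta_1,\eta_2,\eta_3$, the symbol becomes
\[
Q=\frac i3\big[g(\eta_1,\zeta)+g(\eta_2,\zeta)+g(\eta_3,\zeta)\big].
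\]
We decompose $Q$ into the pieces $Q_\bL=Q\,\chi_L(\eta_1)\chi_{L'}(\eta_2)\chi_\lambda(\eta_3)$. By symmetry, we may assume that $L\ge L'\ge\lambda$, at the cost of a multiplicity of at most $6$. Set $\bL=(L,L';\mu_1,\dots,\mu_k,\lambda)$.

If $Q_\bL\ne0$, then one of the $\eta_j$ has modulus in $[N/16,2N]$. Hence $L\ge N/32$ and $\lambda\le4N$. Since $|\bar\zeta|\le4\mu_k<4N/K^2$, it also follows that $\bL$ is a configuration. We claim that
\begin{equation}\label{Q}
Q_\bL\in c\max(\lambda,\mu_k)\,\cS(\bL),
\qquad\text{and}\qquad N\sim L\ \text{ or }\ N\sim\lambda .
\end{equation}

Suppose first that $\lambda>N/64$. Then $\lambda\sim N$. The term $g(\eta_j,\zeta)$ vanishes unless $\eta_j$ is localized at a scale comparable to $N$. Thus \eqref{Q} holds for each of the three terms separately.

Suppose next that $\lambda\le N/64$. Then $g(\eta_3,\zeta)=0$ and $L\sim L'\sim N$. Using $\eta_1=-\eta_2-\bar\zeta-\eta_3$ and \eqref{cancel}, we obtain
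\[
g(\eta_1,\zeta)+g(\eta_2,\zeta)
=\bar\zeta\,p(\eta_2,\zeta)-\eta_3\int_0^1(\partial_\eta g)(-\eta_2-\bar\zeta-\theta\eta_3,\zeta)\,d\theta .
\]
The right-hand side satisfies \eqref{symb} for $\bL$ with $A=c\max(\lambda,\mu_k)$. This proves \eqref{Q}.

We now sort the pieces according to the size of $\lambda$. If $\lambda<K\mu_k$, then $\lambda\le N/64$ and $L\sim N$. By \eqref{U}, \eqref{m1}, and \eqref{Q},
\[
|\Lambda(Q_\bL)|\les N^{-2k\alpha}\,\mu_k^\beta\lambda^\beta\,Y^2E\prod_{j<k}\mu_j^{-1/2}.
\]
Since $\lambda\les\mu_k\le N$ and $\beta<\alpha$, the sum of these terms is $O(Y^2E)$. We put them into $\RR_k$.

If $\lambda\ge K\mu_k$, then $\bL$ is a $(k+1)$-chain. Since $N\les L$ and $s>k\alpha$,
\[
c\lambda=\frac{\lambda N^{2s-2k\alpha}}{\mu_1\cdots\mu_k}
\les\frac{\lambda L^{2s-2k\alpha}}{\mu_1\cdots\mu_k}
=\lambda^2L^{2\alpha}c_\bL .
\]
By \eqref{Q}, only $O(1)$ pairs $(N,N')$ contribute to a given $\bL$. These terms therefore add up to a form $F_{k+1}$ of generation $k+1$.
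\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:E}]
Let $b(\xi)=\xi\jb\xi^{2s}$. The linear flow preserves $E$, and symmetrization gives
\begin{equation}\label{dE}
\frac{dE}{dt}=\frac{2i}3\,\Lambda\big(b(\xi_1)+b(\xi_2)+b(\xi_3)\big).
\end{equation}
We decompose the three frequencies dyadically and order their sizes as $N\ge N'\ge\mu$. Each nonzero piece of the symbol belongs to $\mu N^{2s}\cS(N,N';\mu)$. This is clear if $\mu\sim N$. If $\mu\ll N$, it follows from
\[
b(\xi_1)+b(\xi_2)+b(\xi_3)=-\xi_3\int_0^1b'(\xi_2+\theta\xi_3)\,d\theta+b(\xi_3).
\]
By \eqref{U} and \eqref{m1}, the series converges absolutely. The same bounds hold uniformly for the bounded weights $\jb\xi^{2s}/(1+\varepsilon\jb\xi^{2s})$, for which the analogue of \eqref{dE} is immediate. Letting $\varepsilon\to0$ justifies \eqref{dE} in integrated form.

By \eqref{m1}, the pieces with $\mu=1$ or $N<N_0$ add up to a term $\RR_0$ with $|\RR_0|\le C(N_0)E$. The other pieces make up a form $F_1$ of generation $1$. We apply Lemma \ref{LEM:step} successively for $k=1,\dots,n$, and set
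\[
\wt E=E+\operatorname{Re}(G_1+\dots+G_n).
\]
The forms $F_k$ cancel in $d\wt E$. Finally, we choose $N_0$ so large that $|G_1|+\dots+|G_n|\le\frac12E$.
\end{proof}

\subsection{The blowup criterion}

\begin{proof}[Proof of Theorem \ref{THM:2}]
First let $\beta\le\frac12$. With $C$ as in Proposition \ref{PROP:E}, set
\[
X(t)=\wt E(t)\exp\Big(-2C\int_0^t(1+Y^2)\,dr\Big),
\qquad
T_m=m\wedge\inf\{t<T^*:E(t)\ge m\}.
\]
For $m>E(0)$, we have $T_m<T^*$, and $T_m\uparrow T^*$. By Proposition \ref{PROP:E}, $X(t\wedge T_m)$ is a nonnegative supermartingale. The maximal inequality, followed by the limit $m\to\infty$, gives
\[
\PP\Big(\sup_{t<T^*}X(t)>A\Big)\le\frac{X(0)}A\qquad\text{for all }A>0 .
\]
Hence there is an almost surely finite random variable $\Xi$ such that
\begin{equation}\label{Gr}
E(t)\le\Xi\exp\Big(2C\int_0^t(1+Y^2)\,dr\Big),\qquad0\le t<T^* .
\end{equation}
If $T^*<\infty$, then $E$ is unbounded, and so $\int_0^{T^*}Y^2\,dt=\infty$.

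If $\alpha\le\frac12$, we conclude by applying this to a sequence $\beta\uparrow\alpha$. If $\alpha>\frac12$, we take $\beta=\frac12$. Then $Y\les R$, so $T^*=\infty$ almost surely and there is nothing more to prove.
\end{proof}

\section{A Strichartz estimate and global regularity}\label{SEC:4}

Set
\[
\kappa=\max\Big(\frac{3-2\alpha}7,\ \frac14\Big).
\]
If $\alpha>\frac13$, then $\kappa<\frac13<\alpha$.

\begin{lemma}\label{LEM:Str}
Let $\alpha>0$ and $\beta>\kappa$. There are independent, identically distributed, integrable random variables $V_0,V_1,\dots$ such that the maximal solution with $\|u_0\|_{L^2}=R$ satisfies
\[
\int_{[j,j+1]\cap[0,T^*)}\|u(t)\|_{\CC^{-\beta}}^2\,dt\le(1+R)^4V_j,\qquad j=0,1,\dots .
\]
\end{lemma}

\begin{proof}
In this proof, implicit constants do not depend on $R$. Bounded frequencies are controlled by Bernstein's inequality, so we fix a large dyadic number $N$. Set
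\[
\theta=8\kappa-2+2\alpha,\qquad\tau=\lceil N^\theta\rceil^{-1}.
\]
The inequalities $\kappa\ge\frac14$ and $7\kappa\ge3-2\alpha$ give $\theta\ge2\alpha$ and $\theta\ge1+\kappa$. Thus
\begin{equation}\label{tau}
\tau\le N^{-2\alpha},\qquad N^{1+\kappa}\tau\le1,\qquad N^{\frac{1-\alpha}2}\tau^{-\frac14}\sim N^{2\kappa}.
\end{equation}

On the support of $\chi_N$, the phase $x\xi-w\omega(\xi)$ has second derivative of size $a=|w|N^{\alpha-1}$. By van der Corput's lemma, its oscillatory integral over any subinterval of this support is $O(a^{-1/2})$. By the second derivative test \cite[Theorem 2.2]{GK}, the corresponding exponential sum is $O(a^{-1/2}+Na^{1/2})$. Let $Q_N$ be $P_N^2$ or $N^{-1}\dx P_N$. Partial summation and \eqref{tau} give, on both $\R$ and $\T$,
\begin{equation}\label{disp}
\|S(w)Q_N\|_{L^1\to L^\infty}
\les N^{\frac{1-\alpha}2}\big(|w|^{-\frac12}+N^\alpha|w|^{\frac12}\big)
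\les N^{2\kappa}\,h\big(w/\sqrt\tau\big),
\end{equation}
where $h(y)=|y|^{-1/2}+|y|^{1/2}$.

For an interval $I=[t_0,t_0+\tau]$, set
\[
Z_I=\sup_{t\in I}\frac1\tau\int_Ih\Big(\frac{W_t-W_r}{\sqrt\tau}\Big)\,dr .
\]
By scaling, $Z_I$ has the same law as $Z=Z_{[0,1]}$, defined with $\tau=1$. We check that $\EE Z^2<\infty$. The term $|y|^{1/2}$ is controlled by $\sup_{[0,1]}|W|$. The function $|y|^{-1/2}$ is a multiple of its own Fourier transform. After convolving it with a Gaussian and using Fatou's lemma, we obtain
\[
\sup_{y\in\R}\int_0^1|y-W_r|^{-\frac12}\,dr\les\int_\R|a|^{-\frac12}\Big|\int_0^1e^{iaW_r}dr\Big|\,da .
\]
We also have
\[
\EE\Big|\int_0^1e^{iaW_r}dr\Big|^2=\int_0^1\!\!\int_0^1e^{-a^2|r-r'|/2}\,dr\,dr'\les\jb a^{-2}.
\]
Minkowski's inequality now gives $\EE Z^2<\infty$.

For $t\in I$ with $t<T^*$, the Duhamel formula reads
\[
P_Nu(t)=S(W_t-W_{t_0})P_Nu(t_0)-\int_{t_0}^tS(W_t-W_r)\,\dx P_N(u^2)(r)\,dr .
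\]
For the first term, we use a $TT^*$ argument with \eqref{disp} and Schur's test. It shows that, for each fixed path and all $f\in L^2$,
\[
\int_I\|S(W_t-W_{t_0})P_Nf\|_{L^\infty}^2\,dt\les N^{2\kappa}\tau Z_I\,\|f\|_{L^2}^2 .
\]
For the second term, we use $\|u^2\|_{L^1}=R^2$. By \eqref{tau} and \eqref{disp}, its $L^\infty$-norm is at most
\[
CN^{1+2\kappa}\tau Z_IR^2\le CN^\kappa Z_IR^2 .
\]
Therefore,
\[
\int_{I\cap[0,T^*)}\|P_Nu\|_{L^\infty}^2\,dt\les(1+R)^4N^{2\kappa}\,\tau\,(1+Z_I^2).
\]

We partition $[j,j+1]$ into intervals $I$ of length $\tau=\tau(N)$, and use $\|u\|_{\CC^{-\beta}}^2\le\sum_NN^{-2\beta}\|P_Nu\|_{L^\infty}^2$. This gives the lemma with
\[
V_j=C+C\sum_NN^{2\kappa-2\beta}\,\tau(N)\sum_{I}(1+Z_I^2).
\]
Indeed, $V_j$ is integrable because $\beta>\kappa$, and it is a fixed function of the increments of $W$ on $[j,j+1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:1}]
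Take $\beta=\frac13$, so that $\kappa<\beta<\alpha$. By \eqref{Gr} and Lemma \ref{LEM:Str},
\[
E(t)\le\Xi\exp\Big(2Ct+2C(1+R)^4\sum_{j\le t}V_j\Big),\qquad0\le t<T^* .
\]
The right-hand side is almost surely bounded on bounded time intervals, so $T^*=\infty$. The bound on the growth rate follows from the strong law of large numbers.
\end{proof}

\section{Unconditional well-posedness in $L^2(\T)$}\label{SEC:5}

In this section, $\M=\T$ and $\alpha\ge1$. All solutions have mean zero, so all frequencies below are nonzero integers.

We repeatedly use the following consequence of the Young and Cauchy-Schwarz inequalities. If $|m|\les\prod_{j\ge3}|\xi_j|^{-1}$ on $\Gamma_k$, then
\begin{equation}\label{Y}
\sum_{\Gamma_k}|m|\prod_{j=1}^k|\ft f_j(\xi_j)|\les\prod_{j=1}^k\|f_j\|_{L^2}.
\end{equation}
We also use the bound
\begin{equation}\label{FL}
|\ft{\dx(fg)}(\xi)|\le|\xi|\,\|f\|_{L^2}\|g\|_{L^2}.
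\end{equation}

\begin{lemma}\label{LEM:diff}
Let $u$ and $\wt u$ be $L^2$-solutions with mean zero and with $\|u_0\|_{L^2},\|\wt u_0\|_{L^2}\le R$. Let $\tau_R$ be the first time at which $\|u\|_{L^2}$ or $\|\wt u\|_{L^2}$ exceeds $R$. Then
\[
\EE\sup_{0\le t\le T\wedge\tau_R}\|u(t)-\wt u(t)\|_{L^2}^4\le C(R,T)\,\|u_0-\wt u_0\|_{L^2}^4 .
\]
\end{lemma}

\begin{proof}
The two norms are lower semicontinuous in time. Hence $\tau_R$ is a stopping time, and both norms are at most $R$ on $[0,\tau_R]$. We work on this interval. Implicit constants may depend on $R$, but not on the parameters $J$ and $N_0$ below.

Set $\delta=u-\wt u$, $z=u+\wt u$, and $D=\|\delta\|_{L^2}^2$. The nonlinearities in the equations for $\delta$ and $z$ are $-\dx(z\delta)$ and $-\dx(u^2+\wt u^2)$. Thus, if a form contains $\delta$ exactly twice, then so does each term obtained by applying $\B$ to it.

For $J\ge1$, let $D_J=\sum_\xi\varphi(\xi/J)|\ft\delta(\xi)|^2$ and $b(\xi)=\xi\varphi(\xi/J)$. Then
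\[
\frac{dD_J}{dt}=\Lambda(m;\delta,\delta,z),\qquad m=i\big(b(\xi_1)+b(\xi_2)\big).
\]
Let $x$ and $y$ be the smallest and the largest of $|\xi_1|,|\xi_2|,|\xi_3|$. We have $|m|\les\min(y,J)$, and $m=0$ unless $x\le2J$. Fix $N_0\ge2N_*$. The part of the sum with $y<N_0$ is at most $C(N_0)D$.

\medskip\noindent
$\bullet$ \textbf{Step 1: the first reduction.}
For $y\ge N_0$, Lemma \ref{LEM:res} gives $|\Omega|\ges xy$. The symbol $\sigma=2m\,\mathbf 1_{y\ge N_0}/\Omega^2$ therefore satisfies
\[
|\sigma|\les x^{-2}y^{-1},\qquad|\Omega\sigma|\les x^{-1}.
\]
By \eqref{Y}, the corresponding forms are $O(N_0^{-1}D)$ and $O(D)$, respectively.

To study $\B\Lambda(\sigma;\delta,\delta,z)$, we split the sum according to which argument has the smallest frequency, breaking ties in a fixed way. Call this frequency $\zeta$, so that $|\zeta|=x$. If $\B$ acts on this argument, then \eqref{FL} and the Cauchy-Schwarz inequality bound the result by $CD\sum_\zeta|\zeta|^{-2}$.

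If $\B$ acts on another argument, we obtain a quartic form in frequencies $(\zeta,\eta_1,\eta_2,\eta_3)$. Here $\eta_3$ is the frequency of the remaining argument, so $|\eta_3|\ge y/2$. The symbol $q$ of this form satisfies $|q|\les x^{-2}$. Let $\lambda$ and $L$ be the smallest and the largest of $|\eta_1|,|\eta_2|,|\eta_3|$. In the region $x>\varepsilon_0\lambda$, we have $|q|\les x^{-1}\lambda^{-1}$. By \eqref{Y}, this region contributes $O(D)$.

\medskip\noindent
$\bullet$ \textbf{Step 2: the second reduction.}
In the region $x\le\varepsilon_0\lambda$, we have $L\ge N_0/2$, and Lemma \ref{LEM:res} gives $|\Omega|\ges\lambda L$ for the quartic resonance function. Let $\sigma'=2q/\Omega^2$ in this region, and $\sigma'=0$ elsewhere. Then
\[
|\sigma'|\les x^{-2}\lambda^{-2}L^{-2},\qquad|\Omega\sigma'|\les x^{-2}\lambda^{-1}L^{-1}.
\]
By \eqref{Y}, the corresponding forms are $O(N_0^{-2}D)$ and $O(D)$, respectively.

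Now apply $\B$ to the form with symbol $\sigma'$, and use \eqref{FL}. We are left with the weight $x^{-2}\lambda^{-2}L^{-1}$ and four sequences, one in $\ell^\infty$ and three in $\ell^2$. The factors $x^{-2}$ and $\lambda^{-2}$ are summable, so the two sequences at low frequency need only be bounded. The other two frequencies have size $L$. Since $(|\eta|^{-1})_{\eta\ne0}\in\ell^2$, the factor $L^{-1}$ allows one of those two sequences to be merely bounded as well. Hence these terms are also $O(D)$.

\medskip\noindent
$\bullet$ \textbf{Step 3: conclusion.}
For fixed $J$, the forms with symbols $m$ and $q$ converge absolutely. For $q$, this follows from $|q|\les Jx^{-2}|\eta_3|^{-1}$. By truncation and dominated convergence, \eqref{NF} therefore applies to $\sigma$ and to each $\sigma'$.

Let $G$ be the real part of the sum of the forms with these symbols. Choose $N_0$, depending on $R$, so large that $|G|\le\frac12D$. We have shown that
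\[
d(D_J+G)=\RR\,dt+M\,dW,\qquad|\RR|+|M|\le C(R)\,D,
\]
uniformly in $J$. Set $D^*(t)=\sup_{r\le t\wedge\tau_R}D(r)\le4R^2$. Doob's inequality gives, for $t\le T$,
\[
\Big(\EE\sup_{r\le t\wedge\tau_R}D_J(r)^2\Big)^{\frac12}
\le\frac32D(0)+\frac12\big(\EE D^*(t)^2\big)^{\frac12}
+C(R,T)\Big(\int_0^t\EE D^*(r)^2\,dr\Big)^{\frac12}.
\]
We let $J\to\infty$ using Fatou's lemma, and absorb the second term on the right. Gronwall's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:3}]
Let $u^{(\ell)}$ be the solution with initial data $\varphi(D/\ell)u_0$. By Theorem \ref{THM:1}, it is almost surely global, and it conserves the mass. We may thus apply Lemma \ref{LEM:diff} to any two of these solutions with $R=\|u_0\|_{L^2}$ and $\tau_R=\infty$.

It follows that a subsequence converges almost surely in $C([0,T];L^2(\T))$ for every $T$. The limit is adapted, satisfies \eqref{mild}, and conserves the mass. The bound \eqref{Lip} for these solutions is again a consequence of Lemma \ref{LEM:diff}.

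Finally, let $\wt u$ be any $L^2$-solution with the same initial data. Its paths are weakly continuous, hence locally bounded in $L^2$, so $\tau_R\to\infty$ almost surely as $R\to\infty$. Lemma \ref{LEM:diff} then shows that $\wt u=u$.
\end{proof}

\end{document}
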